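\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\ff}{\mathfrak f}
\newcommand{\fg}{\mathfrak g}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\ee}{\mathsf e}
\newcommand{\ve}{\varepsilon}
\newcommand{\Mreg}{M_{\mathrm{reg}}}
\DeclareMathOperator{\Eu}{Eu}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\Vol}{Vol}
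\DeclareMathOperator{\pr}{pr}

\title{The Chern--Gauss--Bonnet formula on sub-Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a local Chern--Gauss--Bonnet theorem for the horizontal Laplacian on forms of an arbitrary compact sub-Riemannian manifold. At regular points, in every step, the heat supertrace converges to an explicit Euler form built from the curvature of the horizontal bundle and the Brownian loop in the tangent Carnot group. For real analytic structures, with arbitrary singularities, and for almost every smooth structure, it converges on the whole manifold to a curvature measure. This measure is computed on a cycle of tangent cones and can charge the singular set. For some smooth structures no limit measure exists.
\end{abstract}

\section{Introduction}

Our purpose is to establish the following theorem.

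\begin{theorem}\label{main}
Let $M$ be a closed oriented $n$-manifold with a bracket-generating sub-Riemannian structure $\rho:U\to TM$, of any step and possibly of varying rank. Let $\nabla$ be any metric connection on $U$, with curvature $R$, and let $\Delta_\nabla$ be the associated horizontal Laplacian on forms. Denote by $\mu_t$ the $n$-form given by the supertrace of the kernel of $e^{t\Delta_\nabla}$ on the diagonal.
\begin{itemize}
\item[\rm(a)] We have $\int_M\mu_t=\chi(M)$ for all $t>0$. For every $\theta>0$, $\int_M|\mu_t|=O(t^{-\theta})$ as $t\to0$.
\item[\rm(b)] On the open dense set $\Mreg$ of regular points, $\mu_t=\Eu_\nabla+O(\sqrt t)$, locally uniformly with all derivatives, where
\begin{equation}\label{Eu}
\Eu_\nabla=\E\left(\delta_0(\sigma\xi)\left[\exp\left((\nabla\sigma)\xi+\int_0^1(\Ad_{g_\tau}\sigma)_*\mathbf R\,d\tau\right)\right]_n\right).
\end{equation}
In particular, $\chi(M)=\int_M\Eu_\nabla$ for every equiregular structure.
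\item[\rm(c)] If $\rho$ is real analytic, then $\mu_t$ converges weakly to a finite signed measure $\mu$. This measure is the push-forward of an explicit form $\omega_\nabla$ on an integral cycle $\Gamma$, which lies in a Grassmann bundle over $M$ and depends neither on the metric nor on $\nabla$. The form $\Eu_\nabla$ is integrable and
\begin{equation}\label{CGB}
\chi(M)=\int_\Gamma\omega_\nabla=\int_{\Mreg}\Eu_\nabla+\mu(M\setminus\Mreg).
\end{equation}
The same holds for almost every smooth $\rho$, with convergence in the sense of distributions.
\item[\rm(d)] There are a smooth structure of step two on the $4$-torus and a connection for which $\Eu_\nabla$ is not integrable. In this case $\int_M|\mu_t|\to\infty$ and no limit measure exists.
\end{itemize}
\end{theorem}

The notation is defined in Section 2, and the hypotheses of (c) are made precise in Section \ref{sec:singular}. In \eqref{Eu}, $\sigma$ is the natural map from the free nilpotent Lie algebra on $U_x$ onto the Lie algebra of the tangent Carnot group. The variable $\xi$ is the logarithm of the signature of a Brownian motion in $U_x$, and $g_\tau$ is the lift of that motion to the tangent group. The factor $\delta_0(\sigma\xi)$ forces the lift to be a loop. Thus $\Eu_\nabla$ is a polynomial in the curvature of the horizontal bundle and the covariant derivative of the brackets. It involves no vertical complement and no vertical metric. It is a Pfaffian when the brackets are parallel (Corollary \ref{parallel}). The last term in \eqref{CGB} cannot be omitted: on the Grushin sphere it carries the whole Euler characteristic (Example \ref{grushin}).

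For the Levi-Civita connection of a Riemannian metric, (b) is the cancellation conjectured by McKean and Singer \cite{MS} and proved by Patodi \cite{Pat}. The closest sub-Riemannian result is due to Baudoin, Grong and Vega-Molino \cite{BGV}. They treat totally geodesic Riemannian foliations on which the horizontal Laplacian of \cite{BG} is symmetric, a condition that forces step two and mutually isometric tangent cones. Theorem \ref{main} needs no foliation, no symmetry and no regularity. By comparison, the scalar heat kernel has size $t^{-Q/2}$ at a point of homogeneous dimension $Q$, and its trace depends in a delicate way on the singular set \cite{CHT}. Gauss--Bonnet formulas of a different kind are known for almost-Riemannian surfaces \cite{ABS} and for surfaces in contact $3$-manifolds \cite{GHV,BBP}.

The proof starts from the representation of $\Delta_\nabla$ as a sum of squares of Lie derivatives, due to Elworthy, Le Jan and Li \cite{ELL}. Stochastic flows were used for the Riemannian theorem by Kusuoka \cite{Kus}. A parametrix in the spirit of \cite{RS,Bau} identifies $\mu_t$, up to a uniformly small error, with the expected signed density of zeros of a random vector field. Such densities were studied in \cite{NS,MSt}, and our Gaussian computation follows the pattern of \cite{MQ}. The main observation is that this density sees only the \emph{kernel} of the map which evaluates dilated brackets. That kernel stays in a compact Grassmannian however the structure degenerates, and Mohsen \cite{Moh} showed that its limit points describe all the tangent cones of $M$. We take the limit of its graph as a current, as in \cite{Mac,HL}, and we control volumes by tame geometry and by Yomdin's method \cite{Yom}.

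Section 2 introduces the operator and the form $\omega_\nabla$. Section 3 contains the McKean--Singer formula. In Section 4 we compute the small-time limit and prove Theorem \ref{main}. The parametrix and the volume estimates are in the appendices.

\section{Preliminaries}

\subsection{Sub-Riemannian structures and their Gauss maps}\label{sec:gauss}

A sub-Riemannian structure is a Euclidean vector bundle $U$ with a smooth bundle map $\rho:U\to TM$. This includes distributions with a metric and finite families of vector fields. Put $\cF^0=0$ and $\cF^1=\rho(C^\infty(U))$, and let $\cF^{j+1}$ be the $C^\infty(M)$-module generated by $\cF^j$ and $[\cF^1,\cF^j]$. We assume that $\cF^r=C^\infty(TM)$ for some $r$, which is fixed from now on.

Let $\ff(U)=\ff_1\oplus\dots\oplus\ff_r$ be the bundle of free nilpotent Lie algebras of step $r$ generated by $\ff_1=U$. On any graded space, $\alpha_\ve$ denotes multiplication by $\ve^j$ in degree $j$. A \emph{bracket map} is a bundle map $\lambda:\ff(U)\to TM$ such that, for sections $v_i$ of $U$ and $1\le j\le r$,
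\begin{equation}\label{bracket}
\lambda[v_1,[v_2,\dots,v_j]]\equiv[\rho v_1,[\rho v_2,\dots,\rho v_j]]\pmod{\cF^{j-1}}.
\end{equation}
The right side is $C^\infty(M)$-multilinear modulo $\cF^{j-1}$. Hence a local frame of $U$ defines a local bracket map, which sends each Lie polynomial in the frame to the same polynomial in its image under $\rho$. A partition of unity gives a global bracket map $\lambda$, which we fix. By induction on $j$,
\begin{equation}\label{onto}
\lambda\big(C^\infty(\ff_1\oplus\dots\oplus\ff_j)\big)=\cF^j .
\end{equation}

Let $\varpi:\cG\to M$ be the compact bundle of cooriented subspaces of codimension $n$ in $\ff(U)$. Let $\pr:\varpi^*\ff(U)\to\mathcal Q$ be the projection onto the oriented tautological quotient. For $\ve>0$, the \emph{Gauss map} is the section
\[
\Phi_\ve:M\to\cG,\qquad \Phi_\ve(x)=\ker(\lambda_x\alpha_\ve),
\]
cooriented by $T_xM$. We write $\Vol(\Phi_\ve)$ for the volume of its image in a fixed metric on $\cG$.

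A point is \emph{regular} if the spaces $H^j_x=\{X(x):X\in\cF^j\}$ have constant dimensions near it. The structure is \emph{equiregular} if $\Mreg=M$. Near a regular point, $\fg=\bigoplus_jH^j/H^{j-1}$ is the bundle of Lie algebras of the tangent Carnot groups, and $Q=\sum_j j\dim\fg_j$. The graded part of $\lambda$ is a surjective homomorphism $\sigma:\ff(U)\to\fg$, independent of $\lambda$. A splitting of the filtration identifies $\fg$ with $TM$ and orients it. Then $\alpha_\ve^{-1}\lambda\alpha_\ve$ is a polynomial in $\ve$ with constant term $\sigma$. Therefore
\begin{equation}\label{regular}
\text{over }\Mreg,\ \Phi_\ve\text{ extends smoothly to }\ve=0,\text{ with }\Phi_0=\ker\sigma .
\end{equation}

\subsection{Horizontal Laplacian on forms}

For a section $v$ of $U$ and a vector field $Y$, put $\nabla'_vY=[\rho v,Y]+\rho(\nabla_Yv)$. This is tensorial in $v$. It extends to forms by the Leibniz rule, with $\nabla'_vf=(\rho v)f$ on functions. With $(v_a)$ an orthonormal frame of $U$, define
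\[
\delta_\nabla=-\sum_a\iota_{\rho v_a}\nabla'_{v_a},\qquad \Delta_\nabla=-d\delta_\nabla-\delta_\nabla d .
\]
For the Levi-Civita connection, this is the nonpositive Hodge Laplacian. The operator of \cite{BG,BGV} is obtained by restricting their connection $\hat\nabla^\ve$ to the horizontal bundle. See \cite{ELL,GT} for the relation with Weitzenb\"ock formulas.

Every Euclidean bundle with metric connection over a closed manifold embeds isometrically in a trivial bundle in such a way that the connection is the projection of $d$; see \cite{NR} and \cite[Chapter 1]{ELL}. Fix such an embedding $U\subset M\times\R^k$. Let $\pi_x:\R^k\to U_x$ be the orthogonal projection, and put $S=\pi\,d\pi$. Since $\pi\,d\pi\,\pi=0$, for $e\in\R^k$ we have
\begin{equation}\label{gauss}
\nabla(\pi e)=Se,\qquad S|_U=0,\qquad R=S\wedge S^{\top}.
\end{equation}
Let $X_i=\rho(\pi e_i)$, where $(e_i)$ is an orthonormal basis of $\R^k$. These fields generate $\cF^1$.

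\begin{lemma}[\cite{ELL}]
We have $\Delta_\nabla=\sum_i\cL_{X_i}^2$, where $\cL$ is the Lie derivative.
\end{lemma}

\begin{proof}
The operator $\sum_i\iota_{X_i}\cL_{X_i}$ does not depend on the orthonormal basis. Given $x$, choose a basis adapted to $U_x\oplus U_x^\perp$. If $e_i\perp U_x$, then $X_i(x)=0$. If $e_i\in U_x$, then $\cL_{X_i}=\nabla'_{e_i}$ at $x$, by \eqref{gauss}. So $\delta_\nabla=-\sum_i\iota_{X_i}\cL_{X_i}$, and Cartan's formula gives the claim.
\end{proof}

Let $\phi_t$ be the stochastic flow of $d\phi_t=\sqrt2\sum_iX_i(\phi_t)\circ dB^i_t$. The heat semigroup is $P_t\eta=e^{t\Delta_\nabla}\eta=\E(\phi_t^*\eta)$. We use the following standard facts \cite{Kun,ELL}. On smooth forms, $P_t$ commutes with $d$ and $\partial_tP_t=P_t\Delta_\nabla$. For each $l$, the operators $P_t$ are bounded in the $C^l$ norm, uniformly for bounded $t$.

\subsection{Euler forms of random sections}

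Let $E\to Y$ be an oriented vector bundle of rank $n$, let $F$ be a finite-dimensional vector space, and let $A:Y\times F\to E$ be a surjective bundle map. In an oriented local frame write $A_yu=s=(s^1,\dots,s^n)$. For a Schwartz density $f(u)\,du$ on $F$, define
\begin{equation}\label{edef}
\ee(A,f)=\int_F\delta_0(s)\;d_ys^1\wedge\dots\wedge d_ys^n\;f(u)\,du .
\end{equation}
Locally we can split $u=(u',u'')$ so that $(s,u'')$ are linear coordinates on $F$. Then \eqref{edef} is an absolutely convergent integral over $u''$. It is smooth in $y$ and in any parameters of $A$, and it is continuous in $f$ from the Schwartz space to $C^\infty$.

\begin{lemma}\label{elemma}
\begin{itemize}
\item[\rm(i)] The integral \eqref{edef} is unchanged if $s$ is replaced by $a(y,u)s$, where $a$ is a smooth matrix function with $\det a>0$ on the support of $f$. It changes sign if $\det a<0$.
\item[\rm(ii)] $\ee(A,f)$ is a globally defined $n$-form, natural under pull-backs and oriented isomorphisms of $E$. For $T\in GL(F)$, we have $\ee(A,T_*f)=\ee(AT,f)$.
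\item[\rm(iii)] If $Y$ is closed and $\int f=1$, then $\ee(A,f)$ is closed and represents the Euler class of $E$.
\end{itemize}
\end{lemma}

\begin{proof}
On $\{s=0\}$ the wedge product is multiplied by $\det a$, while $\delta_0(as)=|\det a|^{-1}\delta_0(s)$. This proves (i), and (ii) follows. For (iii), rescale a compactly supported Thom form in the fibres to get Thom forms $\Theta_j$ concentrating on the zero section. The forms $\int_F(Au)^*\Theta_j\,f(u)\,du$ represent the Euler class. In the coordinates $(s,u'')$ one sees that they converge uniformly to \eqref{edef}.
\end{proof}

From now on $F$ is the free nilpotent Lie algebra of step $N\ge r$ on $\R^k$. Let $B$ be a standard Brownian motion in $\R^k$. Lift it to the group $\exp F$ by $d\tilde B=\tilde B\circ dB$, starting at the identity, and let $q$ be the density of $\Xi=\log\tilde B_1$. This heat kernel is a Schwartz function and is even \cite[Chapter 1]{FS}. It is also invariant under $\alpha_{-1}$, because $-B$ has the law of $B$.

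Let $U\subset Y\times\R^k$ be a subbundle with its projected connection. Let $\Pi_y:F\to\ff(U_y)$ be the homomorphism induced by $\pi_y$, and let $\sigma:\ff(U)\to E$ be any surjective bundle map. We will compute $\ee(\sigma\Pi,q)$ intrinsically. Let $b$ be a standard Brownian motion in $U_y$ and $\gamma$ its lift to $\exp\ff(U_y)$. Put
\[
\xi=\log\gamma_1,\qquad J_\tau=\frac{\ad_\xi}{e^{\ad_\xi}-1}\,\Ad_{\gamma_\tau}:U_y\to\ff(U_y).
\]
We work in the commutative algebra $\bigoplus_j\Lambda^jT_y^*Y\otimes\Lambda^jE_y$, where products are taken factor by factor without signs. For an orthonormal basis $(v_i)$ of $U_y$ and a linear map $L:U_y\to E_y$, put
\[
L_*\mathbf R=\frac12\sum_{i,j}\langle Rv_j,v_i\rangle\otimes Lv_i\wedge Lv_j .
\]
Choose an oriented basis of $E_y$, and let $[\,\cdot\,]_n\in\Lambda^nT_y^*Y$ be the coefficient of its top exterior product.

The variable $\xi$ is nondegenerate in Malliavin's sense. Hence, for $Z$ in a finite sum of Wiener chaoses, the measure $\E(Z;\,\sigma\xi\in\cdot\,)$ has a smooth density \cite[Chapter V]{IW}. We write $\E(\delta_0(\sigma\xi)Z)$ for its value at $0$, computed in the same basis of $E_y$. Any term of $Z$ having a component of $\sigma\xi$ as a factor contributes zero. So the next formula depends neither on the basis nor on the connection on $E$ used to define $\nabla\sigma$.

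\begin{proposition}\label{formula}
We have
\begin{equation}\label{omega}
\ee(\sigma\Pi,q)=\E\left(\delta_0(\sigma\xi)\left[\exp\left((\nabla\sigma)\xi+\int_0^1(\sigma J_\tau)_*\mathbf R\,d\tau\right)\right]_n\right).
\end{equation}
\end{proposition}

\begin{proof}
Fix $y$. Trivialize $E$ near $y$, and trivialize $U$ by radial parallel transport from $y$. Consider the random section $s=\sigma\Pi\,\Xi$. Since $[\exp(ds)]_n=ds^1\wedge\dots\wedge ds^n$, the left side is $\E(\delta_0(s)[\exp(ds)]_n)$.

Write $B=b+\beta$ with $b=\pi_yB$. The motions $b$ and $\beta$ are independent. For $y'$ near $y$, the element $\Pi_{y'}\Xi$ is the logarithm of the endpoint of the lift of $\pi_{y'}B$. By \eqref{gauss}, the derivative of $\pi_{y'}B$ at $y'=y$ is $S\beta$. Differentiating the equation of the lift gives
\[
(d_y\gamma_1)\gamma_1^{-1}=\int_0^1\Ad_{\gamma_\tau}S\,d\beta_\tau .
\]
There is no It\^o correction, by independence. The formula for the differential of the exponential map now gives, at $y$,
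\[
s=\sigma\xi,\qquad ds=(\nabla\sigma)\xi+G,\qquad G=\int_0^1\sigma J_\tau S\,d\beta_\tau .
\]
Conditionally on $b$, the element $G$ is a centred Gaussian in a commutative algebra. Hence $\E(\exp G\,|\,b)=\exp\big(\frac12\E(G^2\,|\,b)\big)$. Since $R=S\wedge S^\top$, we have $\frac12\E(G^2\,|\,b)=\int_0^1(\sigma J_\tau)_*\mathbf R\,d\tau$. As $s$ is a function of $b$, conditioning on $b$ proves the formula.
\end{proof}

If $E=U$ and $\sigma$ is the projection on the first layer, then \eqref{omega} is the usual Euler form $\Pf(R/2\pi)$. Taking $Y=\cG$, with $U$ pulled back from $M$, we define
\[
\omega_\nabla=\ee(\pr\circ\Pi,q).
\]
This is a smooth closed $n$-form on $\cG$, given by \eqref{omega} with $\sigma=\pr$. In particular, it depends neither on $N$ nor on the embedding of $U$.

\section{Horizontal McKean--Singer theorem}

The operator $\Delta_\nabla$ need not be symmetric, so we use a chain homotopy, as in \cite{AB}, in place of spectral theory. By Theorem \ref{parametrix}, $P_t$ has a smooth kernel for $t>0$.

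\begin{theorem}\label{mckean}
For every $t>0$, we have $\int_M\mu_t=\Str P_t=\chi(M)$.
\end{theorem}

\begin{proof}
If $d\eta=0$, then $P_t\eta-\eta=-d\int_0^tP_s\delta_\nabla\eta\,ds$. So $P_t$ induces the identity on de Rham cohomology. Hodge theory for an auxiliary Riemannian metric gives $1=\mathcal H+dh+hd$, where $\mathcal H$ is the harmonic projection and $h$ is a pseudodifferential operator lowering the degree by one. Therefore
\[
P_t=P_t\mathcal H+d(P_th)+(P_th)d .
\]
The last two terms form the supercommutator of $d$ with a smoothing operator, which has supertrace zero. Finally, $\Str(P_t\mathcal H)=\Str(\mathcal HP_t\mathcal H)=\Str\mathcal H=\chi(M)$.
\end{proof}

\section{Sub-Riemannian Chern--Gauss--Bonnet formula}

Throughout this section, $\ve=\sqrt{2t}$.

\subsection{Reduction to the Gauss map}

Let $u\mapsto V_u$ be the linear map from $F$ to vector fields which sends each bracket of the $e_i$ of length at most $N$ to the same bracket of the $X_i$. We also regard it as a surjective bundle map $V:M\times F\to TM$. Let $\psi_u$ be the time-one flow of $V_u$, and put $q_\ve=(\alpha_\ve)_*q$. Choose an even cutoff function $\zeta$ on $F$, equal to $1$ near $0$ and with small support. Our parametrix is
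\begin{equation}\label{K}
K_t\eta=\int_F\zeta(u)q_\ve(u)\,\psi_u^*\eta\,du .
\end{equation}

\begin{lemma}\label{zeros}
If $N>r(l+n+2)$, then $\mu_t=\ee(V\alpha_\ve,q)+O(t)$ in $C^l(M)$.
\end{lemma}

\begin{proof}
By Theorem \ref{parametrix}, we may replace $P_t$ by $K_t$. In a chart, the kernel of $\psi_u^*$ is $\delta_0(y-\psi_u(x))\,\Lambda(D\psi_u(x)^\top)$. The supertrace of $\Lambda L$ is $\det(1-L)$. So the supertrace of the kernel of $K_t$ on the diagonal is
\[
\Big(\int_F\delta_0(s)\det(D_xs)\,\zeta q_\ve\,du\Big)dx,\qquad s=x-\psi_u(x).
\]
A vector field is invariant under its own flow, so $\frac d{d\tau}\psi_{\tau u}(x)=D\psi_{\tau u}(x)V_u(x)$. Hence
\[
s=-a(x,u)V_u(x),\qquad a(x,u)=\int_0^1D\psi_{\tau u}(x)\,d\tau .
\]
Since $a(x,0)=1$, we have $\det a>0$ on the support of $\zeta$. By Lemma \ref{elemma}(i), the supertrace is $\ee(-V,\zeta q_\ve)$, which equals $\ee(V,\zeta q_\ve)$ by evenness. Finally, $(1-\zeta)q_\ve=O(\ve^\infty)$ in the Schwartz space, and $\ee(V,q_\ve)=\ee(V\alpha_\ve,q)$.
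\end{proof}

The next statement holds uniformly across the singular set.

\begin{proposition}\label{key}
For every $l$ there is a family of $n$-forms $\omega_\ve$ on $\cG$, smooth in all variables near $\ve=0$, such that $\omega_0=\omega_\nabla$ and
\[
\mu_t=\Phi_\ve^*\omega_\ve+O(t)\quad\text{in }C^l(M).
\]
\end{proposition}

\begin{proof}
Take $N$ as in Lemma \ref{zeros}. Let $u$ be an element of degree $j$ of a homogeneous basis of $F$. If $j\le r$, then $V_u-\lambda\Pi u\in\cF^{j-1}$ by \eqref{bracket}. If $j>r$, then $\Pi u=0$ and $V_u\in\cF^r$. In both cases \eqref{onto} gives smooth sections $c_i$ of $\ff_i$, for $i\le\min(j-1,r)$, such that $V_u=\lambda(\Pi u+\sum_ic_i)$. Put
\[
C_\ve u=\Pi u+\sum_i\ve^{j-i}c_i .
\]
This defines bundle maps $C_\ve:M\times F\to\ff(U)$, polynomial in $\ve$, with
\[
C_0=\Pi,\qquad V\alpha_\ve=\lambda\alpha_\ve C_\ve .
\]
They are surjective for small $\ve$, so $\omega_\ve=\ee(\pr\circ C_\ve,q)$ is a smooth family with $\omega_0=\omega_\nabla$. The map $\lambda\alpha_\ve$ induces an oriented isomorphism $\Phi_\ve^*\mathcal Q\to TM$. By Lemma \ref{elemma}(ii), $\ee(V\alpha_\ve,q)=\Phi_\ve^*\omega_\ve$.
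\end{proof}

\begin{theorem}\label{L1}
For every smooth bracket-generating structure and every $\theta>0$, as $t\to0$,
\[
\int_M|\mu_t|\le C\Vol(\Phi_\ve)=O(t^{-\theta}),\qquad
\int_M|\mu_t-\Phi_\ve^*\omega_\nabla|=O(t^{1/2-\theta}).
\]
\end{theorem}

\begin{proof}
For an $n$-form $\eta$ on $\cG$, we have $\int_M|\Phi_\ve^*\eta|\le\sup|\eta|\,\Vol(\Phi_\ve)$. Apply this to $\omega_\ve$ and to $\omega_\ve-\omega_0=O(\ve)$. The volume of a section is bounded below, and Lemma \ref{volumes}(i) bounds it above.
\end{proof}

Together with Theorem \ref{mckean}, this proves Theorem \ref{main}(a).

\subsection{Regular points}

\begin{proof}[Proof of Theorem \ref{main}(b)]
By \eqref{regular} and Proposition \ref{key}, $\mu_t=\Phi_0^*\omega_\nabla+O(\ve)$ in every $C^l$ norm on compact subsets of $\Mreg$. By naturality, $\Phi_0^*\omega_\nabla=\ee(\sigma\Pi,q)$, which is given by \eqref{omega}. Let $g_\tau$ be the image of $\gamma_\tau$ in $\exp\fg_x$. Since $\sigma$ is now a homomorphism,
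\[
\sigma J_\tau=\frac{\ad_{\sigma\xi}}{e^{\ad_{\sigma\xi}}-1}\,\Ad_{g_\tau}\sigma .
\]
In the presence of $\delta_0(\sigma\xi)$, the first factor can be replaced by the identity. This gives \eqref{Eu}. If $\Mreg=M$, the convergence is uniform, and Theorem \ref{mckean} gives $\chi(M)=\int_M\Eu_\nabla$.
\end{proof}

\begin{corollary}\label{parallel}
\begin{itemize}
\item[\rm(i)] The form $\Eu_\nabla$ vanishes wherever $n$ or $Q$ is odd.
\item[\rm(ii)] Suppose that $\ker\sigma\subset\ff(U)$ is parallel. Give $\fg$ the quotient metric and connection, with curvature $R^{\fg}$. Then $\Eu_\nabla=\Pf(R^{\fg}/2\pi)$.
\end{itemize}
\end{corollary}

\begin{proof}
The density $q$ is invariant under $-1$ and $\alpha_{-1}$. These maps commute with $\sigma\Pi$, and their determinants on $\fg$ are $(-1)^n$ and $(-1)^Q$. So (i) follows from Lemma \ref{elemma}.

For (ii), fix $x$, and let $G_0$ be the identity component of the stabilizer of $\ker\sigma_x$ in $SO(U_x)$. The curvature $R_x$ takes values in the Lie algebra of $G_0$, and $\nabla\sigma=0$. So \eqref{Eu} reads $\Eu_\nabla(x)=P(R_x)$ for an invariant polynomial $P$ on that Lie algebra.

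Take any principal $G_0$-bundle with connection over a closed manifold, and form the associated bundles with fibres $U_x$ and $\fg_x$. Proposition \ref{formula} applies to them. By Lemma \ref{elemma}(iii), the Chern--Weil form of $P$ represents the Euler class of the second bundle. So does the Pfaffian. The Chern--Weil homomorphism of a compact connected group is injective, and $BG_0$ can be approximated by closed manifolds. Hence the two polynomials are equal.
\end{proof}

\begin{remark}
In step two, (i) says that the density vanishes unless the rank and the corank are both even, as found in \cite{BGV}. Under the hypotheses of that paper, $R$ has only horizontal form components, and $(\nabla\sigma)\xi$ is an endomorphism of the vertical bundle $\mathcal V$. Then \eqref{Eu} factors as
\[
\Pf(R)\wedge\E\big(\delta_0(\sigma\xi)\det((\nabla\sigma)\xi)\big)\,\mathrm{vol}_{\mathcal V}.
\]
Like the density in \cite{BGV}, this is a horizontal Pfaffian times a L\'evy area factor. Here, however, the vertical part of the area is conditioned to vanish along with $b_1$. We neither use nor assert an equality of the two expressions.
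\end{remark}

\subsection{Singular structures}\label{sec:singular}

We call $\rho$ \emph{real analytic} if, near every point, its matrix is real analytic in some chart of $M$ and some frame of $U$. The frame need not be orthonormal, and the metric and the connection need only be smooth.

We say that a property holds for \emph{almost every} smooth $\rho$ in the following sense. Let $\rho_0$ be any structure with $\cF^r=C^\infty(TM)$. Let $\mathcal P$ be any finite-dimensional space of bundle maps $U\to TM$ that realizes all $(r-1)$-jets at every point; such spaces exist by compactness. Then the property holds for $\rho_0+p$, for Lebesgue almost every $p$ in a ball about $0$ in $\mathcal P$.

Consider the integral cycles $\Gamma_\ve$ in $\cG$ defined by $\Gamma_\ve(\eta)=\int_M\Phi_\ve^*\eta$.

\begin{proposition}\label{cycle}
For real analytic $\rho$, and for almost every smooth $\rho$, the currents $\Gamma_\ve$ converge as $\ve\to0$ to an integral cycle $\Gamma$, which is independent of $\lambda$. In the analytic case, $\Vol(\Phi_\ve)$ is bounded.
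\end{proposition}

\begin{proof}
Let $\lambda'$ be a second bracket map over an open set. By \eqref{bracket} and \eqref{onto}, $\lambda'=\lambda(1+L)$, where $L$ is smooth and strictly lowers the degree. Hence
\[
\Phi'_\ve=T_\ve^{-1}\circ\Phi_\ve,\qquad T_\ve=\alpha_\ve^{-1}(1+L)\alpha_\ve=1+O(\ve).
\]
Over compact subsets, the two Gauss maps therefore have comparable volumes. For a test form $\eta$ supported over such a subset, Lemma \ref{volumes}(i) gives
\[
\Gamma'_\ve(\eta)-\Gamma_\ve(\eta)=O(\ve\Vol(\Phi_\ve))\longrightarrow0 .
\]

By a partition of unity, it now suffices to take $\eta$ compactly supported over one of the cubes $W$ of Appendix \ref{sec:volumes}, and to use the Gauss map $\Phi^W_\ve$ of the local frame. For $0<\ve'<\ve$, Stokes' theorem on $[\ve',\ve]\times W$ gives
\[
\Big|\int_W(\Phi^W_\ve)^*\eta-\int_W(\Phi^W_{\ve'})^*\eta\Big|\le\sup|d\eta|\;w_W(\ve).
\]
Here $w_W(\ve)$ is the $(n+1)$-volume swept out by the Gauss maps with parameter in $(0,\ve)$. By Lemma \ref{volumes}, $w_W(1)$ is finite, so $w_W(\ve)\to0$. Thus $\Gamma_\ve$ converges.

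The same lemma gives $\liminf_{\ve\to0}\Vol(\Phi_\ve)<\infty$, and boundedness in the analytic case. The limit is an integral cycle by the Federer--Fleming closure theorem \cite[4.2.16]{Fed}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}(c)]
Define $\mu(f)=\Gamma((f\circ\varpi)\,\omega_\nabla)$. Since $\Gamma$ has finite mass, $\mu$ is a finite signed measure. Theorem \ref{L1} and Proposition \ref{cycle} give $\int_Mf\mu_t\to\mu(f)$ for smooth $f$. In the analytic case $\int_M|\mu_t|$ is bounded, so this extends to continuous $f$. By part (b), $\mu=\Eu_\nabla$ on the open set $\Mreg$, and so $\Eu_\nabla$ is integrable. Taking $f=1$ and using Theorem \ref{mckean} gives \eqref{CGB}. Neither the metric nor the connection enters the definition of $\Gamma$.
\end{proof}

\begin{example}[Grushin surfaces]\label{grushin}
Let $n=2$ and let $U$ have rank two. Suppose that $\det\rho$ vanishes transversally along a curve $Z$, and that $\rho(U)$ is transverse to $Z$. Locally there are an orthonormal frame $v_1,v_2$ and oriented coordinates $(x,y)$ such that
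\[
\rho v_1=\partial_x,\qquad\rho v_2=x(c\,\partial_x+a\,\partial_y),\qquad a>0 .
\]
We may take $\lambda[v_1,v_2]=a\,\partial_y$. With $\varphi=\arctan(x/\ve)$, the line $\Phi_\ve$ has equations
\[
s^1=u_1+cxu_2=0,\qquad s^2=u_2\sin\varphi+u_3\cos\varphi=0 .
\]
So $\Gamma$ is the graph of $\Phi_0$ plus the strip $\{x=0,\ |\varphi|<\pi/2\}$, oriented by $d\varphi\wedge dy$.

The curvature pulls back to zero on the strip. Put $\kappa=\langle\nabla v_2,v_1\rangle$. At $u=\ell\,(0,\cos\varphi,-\sin\varphi)$ we have $\nabla s^1\wedge\nabla s^2=\ell^2\cos\varphi\,d\varphi\wedge\kappa$. Let $q_0$ be the density of $\xi$. Integrating over $\ell$ and $\varphi$ gives $\kappa$ times
\[
\int_{\R^2}|u_2|\,q_0(0,u_2,u_3)\,du_2\,du_3=\frac1{2\pi}\int_\R|u_2|e^{-u_2^2/2}\,du_2=\frac1\pi .
\]
Orient $U$ by $\rho$ away from $Z$, and orient $Z$ by $\partial_y$. Then
\[
\mu=\Pf(R/2\pi)\big|_{M\setminus Z}+\frac1\pi\,\kappa\big|_Z .
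\]
The integrated identity has the form of the Gauss--Bonnet formula for fronts \cite{SUY}. On the Grushin sphere, $U=S^2\times\R^2$ is flat and $\rho$ is given by two perpendicular infinitesimal rotations. There $\Eu_\nabla=0$, and $\mu$ is the uniform measure of mass $2$ on the equator.
\end{example}

\begin{proof}[Proof of Theorem \ref{main}(d)]
Let $M=(\R/2\pi\mathbb Z)^4$, with coordinates $x_1,x_2,y_1,y_2$. Identify $TM$ with $\C\oplus\C$, the first summand being the $x$-directions. Choose a smooth periodic function $h$ with $h(y)=e^{(-1+i)/y}$ for $0<y<1$. On the trivial bundle $U=\C\oplus\C^2$, put
\[
\rho(v,z_1,z_2)=\big(v,\ z_1\sin x_1+z_2h(y_1)\big),\qquad\nabla=(d+i\sin x_2\,dy_2)\oplus d .
\]
Brackets with $\partial_{x_1}$ show that the structure has step two.

On the cube $(0,1)^4$ the map $\rho$ is onto, so it identifies $U'=(\ker\rho)^\perp$ with $TM$. Hence $\Eu_\nabla$ is the form $\ee$ of the Gaussian section of $U'$ obtained by projecting $B_1$. By Proposition \ref{formula}, it is the Euler form of the projected connection on $U'$. Now $U'$ is the sum of the first factor $\C$ and the line spanned by $(1,\bar w)$, where $w=h(y_1)/\sin x_1$. Therefore
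\[
\Eu_\nabla=c\,\cos x_2\,dx_2\wedge dy_2\wedge w^*\Omega,
\]
where $c\ne0$ and $\Omega$ is the area form of the Riemann sphere.

On $(0,1)^2$, the function $w$ takes every value of modulus greater than $1$ infinitely often. By the area formula, $\int|w^*\Omega|=\infty$. So $\Eu_\nabla$ is not integrable, and no finite measure agrees with it on $\Mreg$. Part (b) and Fatou's lemma give $\int_M|\mu_t|\to\infty$.
\end{proof}

\appendix
\section{Appendices}

\subsection{The parametrix}

\begin{theorem}\label{parametrix}
The operator $P_t$ has a smooth kernel for $t>0$. If $N>r(l+n+2)$ and the support of $\zeta$ is small enough, then the kernel of $P_t-K_t$ is $O(t)$ in $C^l(M\times M)$ for bounded $t$.
\end{theorem}

\begin{proof}
Use a homogeneous basis of $F$, and give each coordinate its degree as weight. Say that a smooth function of $(u,x)$ has \emph{order} $m$ if its Taylor series at $u=0$ contains only monomials of weight at least $m$. On compact sets such a function is $O(\|u\|^m)$, where $\|\cdot\|$ is a homogeneous norm. Derivatives in $x$ preserve the order. A derivative in a coordinate of weight $j$ lowers it by at most $j$.

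\emph{Step 1: the error term.} The right-invariant vector fields on $F$ generated by the $e_i$ are
\[
\tilde X_i(u)=\frac{\ad_u}{e^{\ad_u}-1}\,e_i .
\]
They are divergence free and lower the order by at most one. With $\ve=\sqrt{2t}$, we have $\partial_tq_\ve=\sum_i\tilde X_i^2q_\ve$. Indeed, this holds for the left-invariant fields, and $q_\ve$ is even.

By variation of constants, the derivative of $u\mapsto\psi_u^*$ in the direction $v$ is
\[
\partial_v\psi_u^*=\cL_{Y(u,v)}\psi_u^*,\qquad Y(u,v)=\int_0^1\psi_{\tau u}^*V_v\,d\tau .
\]
The Taylor series of $Y(u,v)$ in $u$ is $\sum_{j\ge0}(\ad V_u)^jV_v/(j+1)!$. In $Y(u,\tilde X_i(u))$, monomials of weight less than $N$ involve only brackets of length at most $N$, and $V$ respects these brackets. To this order, the two power series in $\ad_u$ therefore cancel. Thus $Y(u,\tilde X_i(u))=X_i+W_i(u)$, where the vector field $W_i$ has order $N$. It follows that
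\[
\sum_i\tilde X_i^2\psi_u^*=\sum_i\big(\cL_{X_i+W_i}^2+\cL_{\tilde X_iW_i}\big)\psi_u^* .
\]
Integrating by parts in \eqref{K}, we obtain
\[
\mathcal E_t:=(\partial_t-\Delta_\nabla)K_t=\int_Fq_\ve(u)\,D_u\psi_u^*\,du .
\]
Here $D_u$ is a second-order differential operator on forms. Its coefficients have order $N-1$ and vanish for $u\notin\operatorname{supp}\zeta$. This includes the terms with derivatives of $\zeta$, which vanish near $u=0$.

\emph{Step 2: kernel estimates.} Given $x_0$, choose $n$ basis vectors of degree at most $r$ whose vector fields are independent at $x_0$. Let $u'$ be the corresponding coordinates and $u''$ the others. The map $(x,u)\mapsto(x,\psi_u(x),u'')$ is a diffeomorphism on a product neighbourhood of $(x_0,0)$. Finitely many such neighbourhoods cover $M\times\{0\}$. We take $\operatorname{supp}\zeta$ inside the second factor of each.

Let $a(u,x)$ be a smooth matrix function vanishing for $u\notin\operatorname{supp}\zeta$. Change variables from $u'$ to $y=\psi_u(x)$. This shows that $\int_Fa(u,x)\psi_u^*\,du$ has a smooth kernel, with $C^l$ norm at most
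\[
C\int\sup_{u',x}\,\max_{|\beta|\le l}\big|\partial^\beta_{u',x}a\big|\,du'' .
\]
In particular, $K_t$ has a smooth kernel.

Now take $a=q_\ve c$, with $c$ of order $N-1$. Let $Q_F$ be the sum of the weights of all coordinates on $F$. Since $q$ is a Schwartz function, for every $m$ and $|\beta|\le l$ we have
\[
\big|\partial^\beta_{u',x}a\big|\le C_m\,\ve^{N-1-rl-Q_F}\big(1+\|\alpha_\ve^{-1}u\|\big)^{-m}.
\]
The weights of $u''$ add up to at least $Q_F-rn$. So the kernel is $O(\ve^{N-1-r(l+n)})$ in $C^l$. Locally, write $D_u=\sum_{|\beta|\le2}\partial_x^\beta\circ c_\beta(u,x)$, with $c_\beta$ of order $N-1$. We conclude that the kernel of $\mathcal E_t$ is $O(\ve^{N-1-r(l+n+2)})=O(1)$ in $C^l(M\times M)$.

\emph{Step 3: Duhamel's formula.} For smooth $\eta$, we have $K_t\eta\to\eta$ in $C^\infty$ as $t\to0$. Differentiating $P_{t-s}K_s\eta$ in $s$ gives
\[
K_t-P_t=\int_0^tP_{t-s}\,\mathcal E_s\,ds .
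\]
The operator $P_{t-s}$ acts on the first variable of the kernel of $\mathcal E_s$, and it is uniformly bounded in $C^j$ for $j\le l$. So the right side has a $C^l$ kernel of norm $O(t)$. As $l$ is arbitrary, the kernel of $P_t$ is smooth.
\end{proof}

\subsection{Volume of the Gauss map}\label{sec:volumes}

We use the uniform finiteness theorem for globally subanalytic sets \cite{DM}: in a globally subanalytic family of sets, the number of connected components is bounded. The class of globally subanalytic maps is closed under composition. It contains all semialgebraic maps and all restrictions of analytic maps to compact cubes.

\begin{lemma}\label{tame}
Let $(f_a)$ be a globally subanalytic family of $C^1$ maps from open subsets of $\R^m$ into a fixed bounded subset of $\R^{m'}$. Then the integral of the absolute value of each $m\times m$ minor of $Df_a$ is bounded independently of $a$.
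\end{lemma}

\begin{proof}
Such a minor is $\det Dg_a$, where $g_a$ consists of $m$ components of $f_a$. A point where it is nonzero is isolated in its fibre of $g_a$. So the number of such points in a fibre is uniformly bounded. The area formula gives the claim.
\end{proof}

Cover $M$ by finitely many open coordinate cubes $W$, each with closure in a chart over which $U$ has a frame. In the analytic case, choose these so that $\rho$ is analytic. Let $\Phi_\ve^W$ be the Gauss map of the bracket map defined by the frame. Let $v_W(\ve)$ be its $n$-volume over $W$. Let $w_W(\ve)$ be the $(n+1)$-volume, counted with multiplicity, of the map $(\ve',x)\mapsto\Phi^W_{\ve'}(x)$ on $(0,\ve)\times W$.

\begin{lemma}\label{volumes}
\begin{itemize}
\item[\rm(i)] For every smooth structure, every bracket map and every $\theta>0$, we have $\Vol(\Phi_\ve)=O(\ve^{-\theta})$.
\item[\rm(ii)] If $\rho$ is real analytic, then $\sup_{\ve\le1}v_W(\ve)<\infty$ and $w_W(1)<\infty$ for each $W$.
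\item[\rm(iii)] For almost every smooth $\rho$, we have $\liminf_{\ve\to0}\sum_Wv_W(\ve)<\infty$ and $w_W(1)<\infty$ for each $W$.
\end{itemize}
\end{lemma}

\begin{proof}
Over $W$, use the frame and the Pl\"ucker embedding to write
\[
\Phi_\ve(x)=\big(x,\Psi(\ve,\lambda(x))\big),\qquad\Psi(\ve,\lambda)=\frac{\Lambda^n(\lambda\alpha_\ve)}{|\Lambda^n(\lambda\alpha_\ve)|}.
\]
The map $\Psi$ is bounded, smooth and semialgebraic for $\ve>0$ and $\lambda$ surjective. Each volume is at most a constant times the sum of the integrals of the absolute values of the minors. So (ii) follows directly from Lemma \ref{tame}.

(i) On a compact set of surjective matrices, $|\Lambda^n(\lambda\alpha_\ve)|\ge c\,\ve^{nr}$. Hence the first and second derivatives of $\Psi$ in $\lambda$ are $O(\ve^{-nr})$ and $O(\ve^{-2nr})$. Divide $W$ into $O(\ve^{-\theta})$ cubes of side at most $h=\ve^{\theta/n}$. On each small cube, replace $\lambda$ by its Taylor polynomial of degree $l$ at the centre. The error is $O(h^l)$ in $C^1$, so the polynomial takes surjective values for small $\ve$. Each $n\times n$ minor changes by $O(\ve^{-nr(n+1)}h^l)$, which is bounded once $l$ is fixed large enough. Polynomials of degree $l$ form a semialgebraic family. By Lemma \ref{tame}, each small cube contributes a bounded amount, and (i) follows.

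(iii) Let $\rho=\rho_0+p$, with $p$ in a ball $\mathcal B\subset\mathcal P$ so small that $\cF^r=C^\infty(TM)$ still holds. The bracket map of the frame is a polynomial function $\lambda(z)$ of the jet $z=z(x,p)=j^{r-1}(\rho_0+p)(x)$. Let $\mathcal Z$ be the set of jets in a large open ball for which $\lambda(z)$ is surjective. Consider the bounded semialgebraic map
\[
H(\ve,x,z)=\big(x,\Psi(\ve,\lambda(z))\big)\quad\text{on }(0,1)\times W\times\mathcal Z .
\]
Then $\Phi^W_\ve(x)=H(\ve,x,z(x,p))$, and $D_xz$ is bounded. By the Cauchy--Binet formula, the $(n+1)$-Jacobian of $(\ve,x)\mapsto\Phi_\ve^W(x)$ is at most $C\,m(\ve,x,z(x,p))$. Here $m$ is the sum of the absolute values of the minors of $DH$ of size $n+1$.

For each $x\in\overline W$, the map $p\mapsto z(x,p)$ is an affine surjection. It sends Lebesgue measure on $\mathcal B$ to a measure on $\mathcal Z$ whose density is bounded uniformly in $x$. Therefore
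\[
\int_{\mathcal B}w_W(1)\,dp\le C\int_{(0,1)\times W\times\mathcal Z}m\;d\ve\,dx\,dz .
\]
Each minor involves derivatives in only $n+1$ of the variables. Treat the other variables as parameters and apply Lemma \ref{tame}. The parameters range over a bounded set, so the last integral is finite. Hence $w_W(1)<\infty$ for almost every $p$.

The same argument, with $\ve$ as a parameter and minors of size $n$, gives $\sup_{\ve<1}\int_{\mathcal B}\sum_Wv_W(\ve)\,dp<\infty$. Fatou's lemma completes the proof.
\end{proof}

\end{document}
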